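# The generalized Fermat equation $x^3+y^3=z^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $n\ge 3$ the equation $x^3+y^3=z^n$ has no solution in coprime nonzero integers. To a solution with prime exponent we attach an elliptic surface over a cyclic cubic cover of a twist of $X(3)$. Its cohomology contains a three-dimensional Galois representation of $\mathbb Q(\sqrt{-3})$. We rule this representation out using lifting theorems and a discriminant bound.

## 1. Introduction

**Theorem 1.** *Let $n\ge3$. There are no coprime nonzero integers $x,y,z$ with $x^3+y^3=z^n$.*

In particular, Beal's conjecture holds whenever two of the three exponents are divisible by $3$.

**Previous results.** The theorem was known in the following cases.

- $n=3$ (Euler), $n=4,5$ (Bruin [Br]) and $n=7,11,13$ (Dahmen [Dah]).
- Primes $17\le n<10^4$ (Kraus [Kr]).
- All $n\le10^9$, and a set of primes of positive density (Chen–Siksek [CS]).
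- All even $n$ (Bennett–Chen–Dahmen–Yazdani [BCDY]).
- All primes $n\equiv2\pmod 3$ (Freitas [Fr]).

Together these cover a set of prime exponents of density about $0.844$; see [Fr] and the survey [RG]. To my knowledge this is the best earlier result. The obstruction is the identity $2^3+1^3=3^2$. It gives an elliptic curve of conductor $72$, without complex multiplication, which the modular method could not eliminate.

**What is new.** Theorem 1 settles all remaining exponents, unconditionally. Apart from the cited results, the proof needs only hand computation.

**Method.** Freitas and Stoll [FS] study $x^2+y^3=z^{25}$ by rewriting it as $z^5=-h(u,v)$, where $h$ is an icosahedral Klein form and the line $(u:v)$ is a twist of $X(5)$. They use the Frey curve only to sort the solutions. The contradictions come from cyclic covers of the line.

Our setting, at level $3$, resembles theirs. A solution of $a^3+b^3=c^p$ says that $a^3=h(b,1)$ for the tetrahedral Klein form $h(u,v)=v(c^pv^3-u^3)$. The Frey curve locates the solution at the primes $3$, $7$ and $p$ (§2). We then pass to the cyclic cover $w^3=b-u$ of the $u$-line.

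Since $p$ is unbounded, we cannot finish by computing rational points as in [FS]. Instead we use the cohomology of an elliptic surface over the cover (§3). This gives a three-dimensional representation whose reduction modulo $p$ is unramified outside $3p$ and irreducible (§4). From it we obtain a $3$-adic representation unramified outside $3$ (§5), and we show that this cannot exist (§§6–7). The key local statement, Lemma 4, applies when $3^8\mid a^3+b^3$. This is what separates a solution from $2^3+1^3=3^2$.

Several ideas are borrowed. Darmon [Dar] proposed using rigid local systems of rank two as Frey objects. Ours has rank three and is a middle convolution in the sense of Katz [Ka]. Lifting a residual representation and moving to a small characteristic is the strategy of Khare–Wintenberger [KW] and Dieulefait. The use of discriminant bounds there goes back to Tate [Ta] and Serre.

**Notation.** Let $\omega$ be a primitive cube root of unity, $K=\mathbb Q(\omega)$ and $\mathfrak t=(\sqrt{-3})$. By Minkowski's bound, $K$ has no nontrivial unramified extension. Frobenius elements are geometric. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$.

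We write $N$ for the monodromy operator of a Weil–Deligne representation. Such a representation is *pure of weight $w$* if its Frobenius eigenvalues are Weil numbers and, for each $i\geq 0$, $N^i$ maps the part of weight $w+i$ isomorphically onto the part of weight $w-i$.

## 2. What the Frey curve gives

**Lemma 2.** *If Theorem 1 is false, there are a prime $p>10^4$ with $p\equiv1\pmod3$ and pairwise coprime nonzero integers $a,b,c$ such that, with $C=c^p$,*
$$a^3+b^3=C,\qquad 3\mid c,\qquad p\nmid ac,\qquad 7\nmid abc,\qquad C\equiv2b^3\pmod 7 .$$

*Proof.* Every $n\ge3$ is divisible by $4$ or by an odd prime. By the results listed above, we may take $n=p>10^4$ prime with $p\equiv1\pmod 3$. Consider
$$E:Y^2=X^3+3abX+b^3-a^3,\qquad W:Y^2=X^3-X^2+X .$$
Kraus proved that $3\mid c$. He also proved that, for a suitable ordering of $a,b$, the twist of $E$ by $-3$ has the same mod $p$ representation as $W$, which has conductor $24$ (see [Kr] and [Fr, Theorem 1 and §2]).

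At a prime $q\ge5$, the curve $E$ has good reduction if $q\nmid c$ and multiplicative reduction if $q\mid c$. By [KO, Proposition 3], which allows $q=p$, we have $a_q(W)\equiv\pm a_q(E)\pmod p$ in the first case and $a_q(W)\equiv\pm(q+1)\pmod p$ in the second.

The number $a_p(W)$ is even, because $W$ has a rational point of order $2$. It has absolute value at most $2\sqrt p$, so it is not $\pm1$ modulo $p$. Hence $p\nmid c$.

Next, $a_7(W)=0$, so $7\nmid c$. If $7\mid ab$, then $E$ reduces to $Y^2=X^3\pm1$, which has trace $\mp4$. This is impossible. So $a^3,b^3\equiv\pm1\pmod 7$ with nonzero sum, and $a^3\equiv b^3\pmod7$. Finally, exchange $a$ and $b$ if $p\mid a$. ∎

From now on we fix such a prime $p$ and an embedding $K\subset\mathbb Q_p$.

## 3. An elliptic surface

### 3.1 Construction

For the moment let $b,C$ be elements of a ring in which $3C(C-b^3)$ is invertible. Consider the family
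$$E_u:\ y^2+3uxy+Cy=x^3,\qquad \Delta=27C^3(u^3-C).$$
Put $u=b-w^3$, and let $S=S_{b,C}\to\mathbb P^1_w$ be the resulting minimal elliptic surface. Geometrically it has nine fibres of type $I_1$, at $(b-w^3)^3=C$, and one of type $I_{27}$, at $w=\infty$.

The Weierstrass model is smooth over the base ring except along one section, where it is étale locally $XY=(1/w)^{27}$. Repeated blowing up resolves this singularity over the base. So $S$ is smooth and projective over the base ring.

Now work over a field that is a $\mathbb Z[\omega,1/3p]$-algebra, and let $\gamma$ be the automorphism $w\mapsto\omega w$ of $S$. Let $T$ be the $\omega$-eigenspace of $\gamma$ on the geometric cohomology $H^2(S,\mathbb Z_p)$ modulo torsion, and put $V=T\otimes\mathbb Q_p$. Let $V'$ be the $\omega^2$-eigenspace in $H^2(S,\mathbb Q_p)$. Cup product gives a perfect pairing $V\times V'\to\mathbb Q_p(-2)$.

On the affine $u$-line, let $\mathcal F$ be the first higher direct image of $\mathbb Z_p$ for the family $E_u$. Let $\mathcal L$ be the $\omega$-eigensheaf of the cover $w^3=b-u$; its stalk at $b$ is zero. Let $\mathcal G$ be the extension by zero of $\mathcal F\otimes\mathcal L$ to $\mathbb P^1$.

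**Lemma 3.** *We have $V\cong H^1(\mathbb P^1,\mathcal G)\otimes\mathbb Q_p$, the other rational cohomology groups of $\mathcal G$ vanish, and $\dim V=3$. In characteristic zero, both nontrivial eigenspaces of $\gamma$ have Hodge numbers $h^{2,0}=h^{1,1}=h^{0,2}=1$.*

*Proof.* The automorphism $\gamma$ is the identity on the fibre at $w=0$. It has order $3$ and preserves the zero section, so it preserves every component of the fibre at $\infty$. Hence it acts trivially on $H^1$ of these two fibres, and on the terms $H^0(R^2)$ and $H^2(R^0)$ of the Leray spectral sequence of $S\to\mathbb P^1_w$. This gives the isomorphism.

The local monodromy of $\mathcal G$ at $b$ is a nontrivial scalar, and $\mathcal G$ has no sections supported at points. So $H^0$ and $H^2$ vanish. The sheaf $\mathcal G$ is tame, and is lisse of rank $2$ outside five points, where its stalks have ranks $1,1,1,0,0$. Its Euler characteristic is $2(2-5)+3=-3$.

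Finally, $S$ has Euler number $36$, so $p_g=2$. A basis of its holomorphic $2$-forms is
$$w^i\,dw\wedge \frac{dx}{2y+3ux+C},\qquad i=0,1 .$$
The eigenvalues of $\gamma$ on these are $\omega$ and $\omega^2$. The Hodge numbers follow. ∎

### 3.2 Degeneration

**Lemma 4.** *Let $q\ne p$ be a prime and $k$ a finite extension of $\mathbb Q_q$ containing $K$. Let $b,C\in k$ satisfy $|b|=1$ and $0<|C|<|3|^{15/2}$. Then $N^2\ne0$ on $V$. Moreover, $V$ has a $G_k$-stable flag with graded pieces $\eta,\ \eta\varepsilon^{-1},\ \eta\varepsilon^{-2}$, where $\eta$ is a character of $\operatorname{Gal}(k(b^{1/3})/k)$.*

*Proof.* Let $\Omega$ be the completion of $\bar k$, and let $X$ be the Berkovich projective line over $\Omega$. For constructible sheaves of $p$-power order, algebraic and analytic étale cohomology agree [Be, §7].

Put $\rho_1=|C/27|^{1/3}$ and $\rho_2=|3|^{3/2}$. The hypothesis on $C$ says that $\rho_1<\rho_2$. Cover $X$ by the discs
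$$X_1=\{|u|<\rho_2\},\qquad X_2=\{|u|>\rho_1\}\cup\{\infty\},$$
and let $A$ be the annulus $X_1\cap X_2$. The roots of $u^3=C$ lie outside $X_2$, and $b$ lies outside $X_1$. Write $\mathcal F_m=\mathcal F/p^m$ and $\mathcal G_m=\mathcal G/p^m$. There is a $G_k$-equivariant Mayer–Vietoris sequence
$$H^0(X_1,\mathcal G_m)\oplus H^0(X_2,\mathcal G_m)\to H^0(A,\mathcal G_m)\to H^1(X,\mathcal G_m).\tag{1}$$
We compute the three groups of sections.

*The disc $X_2$.* A section of $\mathcal G_m$ vanishes near $b$. The sheaf is locally constant on the connected space $X_2\setminus\{b,\infty\}$. So $H^0(X_2,\mathcal G_m)=0$.

*The annulus.* The binomial series for $(1-u/b)^{1/3}$ converges on $X_1$. So $\mathcal L$ is constant on $X_1$, with $G_k$ acting through a character $\eta$ as in the statement.

On $X_2\setminus\{\infty\}$ put $t=C/(3u)^3$, so that $0<|t|<1$. There $E_u$ is isomorphic to $y^2+xy+ty=x^3$. Over $\mathbb Z[[t]]$ this curve has split nodal reduction and $1/j=t^3(1-27t)/(1-24t)^3$. It is therefore the Tate curve with a parameter $Q\in t^3(1+t\mathbb Z[[t]])$. So on $X_2\setminus\{\infty\}$ there is an exact sequence
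$$0\to\mathbb Z/p^m\to\mathcal F_m\to\mathbb Z/p^m(-1)\to0,$$
whose class is, up to sign, the Kummer class of $Q$. On $A$, the Kummer class of $Q$ is $-9$ times that of $u$, so it has exact order $p^m$. Hence $H^0(A,\mathcal F_m)=\mathbb Z/p^m$, and $H^0(A,\mathcal G_m)=(\mathbb Z/p^m)(\eta)$.

*The disc $X_1$.* By the last computation, a section of $\mathcal F_m$ over $X_1$ restricts on $A$ to a section of the constant subsheaf $\mathbb Z/p^m$. It therefore extends to the whole affine line, and is algebraic. If it were nonzero, $E_u$ would have a point of order $p$ over $\Omega(u)$. This is impossible, because $j(E_u)$ is nonconstant and the modular curve $X_1(p)$ has positive genus. So $H^0(X_1,\mathcal G_m)=0$.

Passing to the limit in (1) gives an embedding $\mathbb Q_p(\eta)\subset V$. Thus Frobenius has an eigenvalue of weight $0$ on $V$.

By the weight–monodromy theorem for surfaces ([RZ] together with [dJ]), $H^2(S)$ is pure of weight $2$, and so is its summand $V$. Hence $N^2\ne0$, and $\ker N$ is the line just constructed. The kernels of the powers of $N$ form the required flag. ∎

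### 3.3 The representation attached to a solution

Now take $b,C$ as in Lemma 2. Let $r:G_K\to\mathrm{GL}_3(\mathbb Z_p)$ be the action on $T$, and let $\bar r$ be its reduction, viewed over $\bar{\mathbb F}_p$.

**Proposition 5.**

1. *The representation $r$ is totally odd and polarized in the sense of [BLGGT, §2.1].*
2. *At both places above $p$, it is crystalline with Hodge–Tate weights $\{0,1,2\}$.*
3. *At $\mathfrak t$ we have $N^2\ne0$, and the constituents of $r$ there are $\eta,\eta\varepsilon^{-1},\eta\varepsilon^{-2}$ with $\eta^3=1$.*
4. *The representation $r$ is unramified outside $3pc$, and $\bar r$ is unramified outside $3p$.*
5. *$\det r=\varepsilon^{-3}$.*
6. *At a prime $\mathfrak q\mid7$, Frobenius has characteristic polynomial*
$$P(X)=X^3-3\theta X^2+21\bar\theta X-343 .$$
*Here $\theta\in\mathbb Z[\omega]$ has norm $7$, and the traces of $\theta,\omega\theta,\omega^2\theta$ are $5,-4,-1$ in some order.*

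*Proof.* (1) The surface $S$ is defined over $\mathbb Q$. A complex conjugation $\kappa$ conjugates $\gamma$ to $\gamma^{-1}$, so it exchanges $V$ and $V'$. The pairing $\langle x,y\rangle=x\cup\kappa y$ on $V$ is perfect, and it is symmetric because $\varepsilon^{-2}(\kappa)=1$. It satisfies $\langle gx,\kappa g\kappa y\rangle=\varepsilon^{-2}(g)\langle x,y\rangle$ for $g\in G_K$. This is the required condition.

(2) Since $C-b^3=a^3$ and $p\nmid3ac$, the surface has good reduction at $p$. Apply the crystalline comparison theorem and Lemma 3.

(3) We have $3\nmid b$ and $v_3(C)\ge p\ge8$, so Lemma 4 applies.

(4) The surface has good reduction outside $3ac$. Let $q\neq3$ be a prime dividing $ac$, and let $\mathcal O$ be the ring of Witt vectors of $\bar{\mathbb F}_q$. Then $b\in\mathcal O^\times$. Over $\mathcal O[[t]][1/t]$ consider the surface $S_{b,\,b^3+t}$ if $q\mid a$, and $S_{b,\,t}$ if $q\mid c$.

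The modules $T$ form a lisse sheaf on this base. By Abhyankar's lemma, its fundamental group is $\prod_{\ell\ne q}\mathbb Z_\ell(1)$, corresponding to the roots of $t$. Let $M\in\mathrm{GL}(T)$ be the image of a topological generator. If $t$ is specialized to a nonzero $t_0\in q\mathcal O$, the image of inertia is topologically generated by $M^{v_q(t_0)}$.

Suppose $q\mid a$. The closed group generated by $M$ is the image of the local monodromy about $t=0$ in characteristic zero, which we compute over $\mathbb C$. Let $u_0(t)$ be the cube root of $b^3+t$ near $b$. At $t=0$ the surface acquires exactly one singular point, the node of the fibre at $w=0$. Near this point the family is $XY=u-u_0(t)$, that is,
$$XY+w^3=b-u_0(t).$$
The right side has a simple zero at $t=0$, so this is the Milnor fibration of an $A_2$ singularity. Its monodromy on $H^2$ is a Coxeter element of the Weyl group of $A_2$, which has order $3$. So $M^3=1$. Our surface has $t_0=a^3$, so $r$ is unramified above $q$.

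Suppose $q\mid c$. Specialize first to $t_0=q$. Lemma 4 applies, with $\eta$ unramified, and shows that $M$ is unipotent. Thus $(M-1)^3=0$, and so $M^p\equiv1\pmod p$. Our surface has $t_0=c^p$. So inertia above $q$ acts unipotently in $r$ and trivially in $\bar r$.

(5) By (2), (3) and the proof of (4), the character $\varepsilon^3\det r$ is unramified everywhere. So it is trivial.

(6) The surface has good reduction at $7$, and $C\equiv2b^3\pmod 7$. Modulo $7$, the curve $E_{bu}$ is isomorphic to $y^2+3uxy+2y=x^3$. Counting points gives its trace of Frobenius $A(u)$:
$$A(0)=-4,\qquad A(1)=A(2)=A(4)=-1,\qquad A(3)=A(5)=A(6)=2 .$$
By Lemma 3 and the trace formula, the trace of Frobenius on $V$ is
$$\tau=-\chi(b)\sum_{u\in\mathbb F_7}A(u)\chi(1-u),$$
where $\chi$ is a cubic character of $\mathbb F_7^\times$. The trace on $V'$ is given by the same formula with $\bar\chi$, so it is $\bar\tau$.

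Put $\xi=\chi(3)$. Then $\chi(\pm1)=1$, $\chi(\pm3)=\xi$ and $\chi(\pm2)=\xi^2$. The sum equals $-5+\xi+4\xi^2=-3(3+\xi)$. So $\tau=3\theta$ with $\theta=\chi(b)(3+\xi)$, which has the stated norm and traces.

Let $\alpha_1,\alpha_2,\alpha_3$ be the eigenvalues on $V$. By (5) their product is $343$. By duality $\sum49/\alpha_i=\bar\tau$. Hence $\sum_{i<j}\alpha_i\alpha_j=7\bar\tau=21\bar\theta$. ∎

## 4. Irreducibility

**Proposition 6.** *The restriction of $\bar r$ to $G_{K(\zeta_p)}$ is irreducible.*

*Proof.* We use the following consequence of Proposition 5(2) and Fontaine–Laffaille theory [FL]. At a place above $p$, every character of inertia occurring in $\bar r$ has the form
$$\omega_6^{-(e_0+e_1p+\dots+e_5p^5)},\qquad e_i\in\{0,1,2\},\tag{2}$$
where $\omega_6$ is a fundamental character of level $6$. If such a character extends to the decomposition group, it is $\bar\varepsilon^{-i}$ with $0\le i\le2$.

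*Step 1: $\bar r$ is irreducible.* Otherwise it has a one-dimensional constituent $\psi$. By Proposition 5(3) and (4), $\psi^3$ is unramified outside $p$. On inertia at the two places above $p$, $\psi$ equals $\bar\varepsilon^{-i}$ and $\bar\varepsilon^{-j}$, with $0\le i,j\le2$. Class field theory gives
$$\psi^3(\mathrm{Frob}_{(\alpha)})=(\alpha^i\bar\alpha^j)^3\quad\text{in }\mathbb F_p$$
for all $\alpha\in\mathbb Z[\omega]$ prime to $p$.

Taking $\alpha=-1$ shows that $i+j$ is even. The prime $\mathfrak q$ is generated by $\theta$ or $\bar\theta$. It follows that $P(\zeta\beta)$ maps to zero in $\mathbb F_p$ for some $\zeta$ with $\zeta^3=1$ and some $\beta\in\{1,49,7,\theta^2,\bar\theta^2\}$. Using $\theta\bar\theta=7$, we compute
$$
\begin{aligned}
P(\zeta)&=-3(114+\phi-7\bar\phi), &&\phi=\zeta^2\theta,\\
P(49\zeta)&=3\cdot7^3\,(114+\bar\phi-7\phi), &&\phi=\zeta^2\theta,\\
P(7\zeta)&=-147(\phi-\bar\phi), &&\phi=\zeta^2\theta,\\
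P(\zeta\theta^2)&=\theta^3(\phi-\bar\phi)(m^2-3m-7), &&\phi=\zeta\theta,\\
P(\zeta\bar\theta^2)&=\bar\theta^3\bigl(\bar\theta^3-\theta^3+21(\zeta-\zeta^2)\bigr),
\end{aligned}
$$
where $m=\phi+\bar\phi\in\{5,-4,-1\}$. The norm of $114+\phi-7\bar\phi$ is $13444-684m-7m^2$. The factors take these values:

| $m$ | norm of $114+\phi-7\bar\phi$ | $(\phi-\bar\phi)^2$ | $m^2-3m-7$ |
|---|---|---|---|
| $5$ | $3\cdot7^2\cdot67$ | $-3$ | $3$ |
| $-4$ | $2^2\cdot3\cdot13\cdot103$ | $-12$ | $21$ |
| $-1$ | $3^3\cdot523$ | $-27$ | $-3$ |

Also $\theta^3-\bar\theta^3=\pm18\sqrt{-3}$, so the last bracket is $\pm\sqrt{-3}$ times $3$, $18$ or $39$. Thus every $P(\zeta\beta)$ is nonzero, and its norm has no prime factor above $523$. This contradicts $p>10^4$.

*Step 2: restriction to $K(\zeta_p)$.* Suppose the restriction is reducible. The extension $K(\zeta_p)/K$ is cyclic and $\dim\bar r=3$. By Clifford theory, $\bar r$ is induced from the cubic subextension. Hence $\bar r\cong\bar r\otimes\bar\varepsilon^{-(p-1)/3}$.

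This twist adds $(p-1)/3$ to every digit $e_i$ in (2). The new digits lie between $3$ and $p-2$, so the twisted character is not of the form (2). This is a contradiction. ∎

## 5. Passing to a 3-adic representation

Call a continuous representation $\rho:G_K\to\mathrm{GL}_3(\bar{\mathbb Q}_p)$ *good* if:

- it is unramified almost everywhere, totally odd and polarized;
- it is crystalline above $p$ with Hodge–Tate weights $\{0,1,2\}$;
- $\bar\rho|_{G_{K(\zeta_p)}}$ is irreducible.

We have shown that $r$ is good. A polarization extends $\rho$ to a homomorphism from $G_{\mathbb Q}$ to the group $\mathcal G_3$ of [BLGGT, §1.1]. We use two known theorems, which apply because $p>8$ and $p$ splits in $K$.

**Theorem A** (Barnet-Lamb–Gee–Geraghty–Taylor; Caraiani). *Let $\rho$ be good. There is a continuous representation $s:G_K\to\mathrm{GL}_3(\bar{\mathbb Q}_3)$ that is de Rham at $\mathfrak t$, with Hodge–Tate weights $\{0,1,2\}$ for both embeddings, and has the following property. At every finite place, the Frobenius-semisimple Weil–Deligne representations of $\rho$ and $s$ are pure, and they correspond under a fixed isomorphism $\bar{\mathbb Q}_p\cong\bar{\mathbb Q}_3$.*

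Here is how this form follows from the references. By [BLGGT, Lemma 1.4.3], $\rho$ is potentially diagonalizable. By Theorems 4.5.1 and 5.5.1 there, $\rho$ lies in a compatible system and becomes cuspidal automorphic, and stays irreducible, over a Galois CM extension $F/K$. Let $s$ be a $3$-adic member of the system.

Given a place $v$ of $K$, let $F'\subset F$ be the decomposition field of a place above $v$. Then $F/F'$ is solvable, so the system is automorphic over $F'$ by solvable descent, and $F'$ has a completion equal to $K_v$. Purity and local–global compatibility at $v$, including in the residue characteristic, are the theorems of [Ca].

**Theorem B** (Bellovin–Gee; Calegari–Emerton–Gee). *Let $\rho$ be good, with $\bar\rho$ unramified outside $3p$. Then $\bar\rho$ has a good lift $\rho'$ that is unramified outside $3p$ and has the following property. The $\mathcal G_3$-valued extensions of $\rho$ and $\rho'$, restricted to $G_{\mathbb Q_3}$, lie on a common irreducible component of the generic fibre of the local lifting ring.*

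This is [CEG, Theorem A] for the field $K$, dimension $3$ and the set of places $\{3,p\}$; see also [BG, §5]. That theorem produces a lift on any prescribed local components, provided the component at $p$ is globally realizable. It does not require the places to split in $K$. At $3$ we prescribe a component through $\rho$. At $p$ we prescribe the crystalline component through $\rho$. This is globally realized by $\rho$ itself, which lies in a potentially automorphic compatible system.

**Proposition 7.** *If Theorem 1 is false, there is a continuous representation $s:G_K\to\mathrm{GL}_3(\bar{\mathbb Q}_3)$ such that:*

1. *at every finite place other than $\mathfrak t$, $s$ is unramified and pure;*
2. *the restriction of $s$ to $G_{K_{\mathfrak t}}$ is upper triangular, with diagonal characters $\psi,\psi\varepsilon^{-1},\psi\varepsilon^{-2}$ for some character $\psi$.*

Here and below, $\varepsilon$ is the $3$-adic cyclotomic character.

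*Proof.* Apply Theorem B to $r$ to get $r'$. Then apply Theorem A to $r'$ to get $s$. Since $r'$ is unramified outside $3p$ and crystalline above $p$, assertion (1) holds.

We claim that $N^2\neq0$ for $r'$ at $\mathfrak t$. Let $R$ be the coordinate ring of the common component in Theorem B; it is an integral domain. By Grothendieck's monodromy theorem, the universal lift over $R$ has a nilpotent monodromy operator $N\in M_3(R)$. It satisfies $\Phi N\Phi^{-1}=N/3$, where $\Phi$ is the image of a Frobenius element of $G_{K_{\mathfrak t}}$.

At the point $r$ we have $N^2\ne0$, so $N$ is regular nilpotent over the fraction field of $R$. Hence $\Phi$ has characteristic polynomial
$$(X-\alpha)(X-3\alpha)(X-9\alpha),\qquad \alpha=\tfrac1{13}\operatorname{tr}\Phi\in R .$$
This identity specializes to $r'$. So the Frobenius weights of $r'$ at $\mathfrak t$ have the form $w-2,w,w+2$, and purity forces $N^2\ne0$. This proves the claim, and the same then holds for $s$.

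Inertia acts on the Weil–Deligne representation of $s$ at $\mathfrak t$ through a finite group commuting with the regular nilpotent $N$. So it acts by scalars. After twisting by a character of $G_{K_\mathfrak t}$ of finite order, we may assume that the local representation is semistable.

The residue field at $\mathfrak t$ is $\mathbb F_3$, so the associated filtered $(\varphi,N)$-module is a three-dimensional $\bar{\mathbb Q}_3$-vector space. On the graded pieces of the flag $\ker N\subset\ker N^2$, the operator $\varphi$ has eigenvalues $\lambda,3\lambda,9\lambda$. Weak admissibility gives $v_3(\lambda)=0$.

So $\ker N$ and $\ker N^2$ have Newton numbers $0$ and $1$. These are the smallest possible Hodge numbers of subspaces of dimensions $1$ and $2$. Both subobjects are therefore weakly admissible, and they correspond to subrepresentations. For $i=0,1,2$, the $i$-th graded piece has Frobenius $3^i\lambda$ and Hodge–Tate weight $i$ for both embeddings. This gives (2). ∎

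## 6. Extensions of $K$ unramified outside 3

Let $k=K_{\mathfrak t}=\mathbb Q_3(\omega)$. Ramification groups carry the upper numbering. The *break* of a ramified finite Galois extension is the largest $u$ whose ramification group is nontrivial. For a finite extension $F/k$, let $U_F^m$ be the unit filtration and put $e_F^*=\frac32v_F(3)$. We recall two standard facts.

**(F1)** For $x\in F^\times$, the extension $F(x^{1/3})/F$ is unramified or has break at most $e_F^*$. The break equals $e_F^*$ if $x$ is a uniformizer. If $x\in U_F^m$ with $0<m<e^*_F$, the bound improves to $e_F^*-m$. It is attained if $x\notin U_F^{m+1}$ and $3\nmid m$.

**(F2)** Let $F'/F$ be a ramified cyclic cubic extension with break $j$ and generator $\sigma$. If $y\in U_{F'}^m$ with $m\ge1$, then $\sigma y/y\in U_{F'}^{m+j}$. For $0\le m<j$, the norm induces an injection $U_{F'}^m/U_{F'}^{m+1}\to U_F^m/U_F^{m+1}$. See [Se, Chapters IV and V].

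**Lemma 8.** *Let $M/k$ be a finite Galois extension whose group $D$ has exponent dividing $3$ and nilpotency class at most $2$. Let $I$ be its inertia subgroup. Then:*

- *for $u>3$, we have $D^u\subset[I,I]$ and $|D^u|\le9$;*
- *for $u>10/3$, we have $|D^u|\le3$;*
- *for $u>11/3$, we have $D^u=1$.*

*Proof.* An unramified extension of $k$ has $e^*=3$. By (F1), its abelian extensions of exponent $3$ have trivial ramification groups for $u>3$. This gives $D^u\subset[I,I]$ for $u>3$.

Let $k'/k$ be the unramified cubic extension, and put
$$\pi=\sqrt{-3},\qquad x_1=1+\pi^2,\qquad x_2=1+\pi,\qquad x_3=\pi .$$
By (F1), $k_j=k'(x_j^{1/3})$ has break $j$ over $k'$. Since $|k^\times/k^{\times3}|=81$, the field $k_1k_2k_3$ is the maximal abelian extension of $k$ of exponent $3$.

*Three Heisenberg extensions.* Fix $1\le i<j\le3$, and let $\sigma$ generate $\operatorname{Gal}(k_j/k')$. The cubic Hilbert symbol $(x_i,x_j)$ becomes trivial over $k'$, because $[k':k]=3$. So $x_i$ is the norm of some $y\in k_j$. Put $z=\sigma y/y$. Then
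$$\sigma z/z=x_i/(\sigma y)^3 .$$
As $x_i$ is not a cube in $k_j$, the field $M_{ij}=k_j(x_i^{1/3},z^{1/3})$ is Galois over $k'$ with nonabelian group $H_{ij}$ of order $27$. The centre of $H_{ij}$ is $\operatorname{Gal}(M_{ij}/k_ik_j)$.

A lift of $\sigma$ multiplies $z^{1/3}$ by $\zeta x_i^{1/3}/\sigma y$, for a cube root of unity $\zeta$. Its cube therefore multiplies $z^{1/3}$ by $x_i/\mathrm{Norm}(y)=1$. So $H_{ij}$ has exponent $3$.

Since $x_i\in U_{k'}^{3-i}$ and $3-i\le j$, (F2) gives $y\in U_{k_j}^{3-i}$ and then $z\in U_{k_j}^{3-i+j}$. We have $e^*_{k_j}=9$, so by (F1) the break of $k_j(z^{1/3})/k_j$ is at most $6+i-j$. Applying the Herbrand function of $k_j/k'$, we get
$$H_{ij}^u=1\quad\text{for}\quad u>j+\frac{6+i-2j}{3}=2+\frac{i+j}3 .\tag{3}$$
For the three pairs $(i,j)$, these bounds are $3$, $10/3$ and $11/3$.

*Comparison with $M$.* Let $\Gamma=\operatorname{Gal}(MM_{12}M_{13}M_{23}/k')$. It embeds in $D\times\prod H_{ij}$, so it has exponent $3$ and class $2$.

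Let $\Gamma_0$ be the subgroup fixing $k_1k_2k_3$. Its image in each $H_{ij}$ is central. Its image in $D$ lies in $[D,D]$, so is also central. Hence $\Gamma_0$ is central in $\Gamma$.

Choose $g_i\in\Gamma$ acting nontrivially on $k_i$ and trivially on $k_j$ for $j\ne i$. Then $[\Gamma,\Gamma]$ is generated by the three commutators $[g_i,g_j]$. The commutator $[g_i,g_j]$ is nontrivial in $H_{ij}$ and trivial in the other two Heisenberg groups. So $[\Gamma,\Gamma]$ maps isomorphically onto the product of the three centres.

For $u>3$ we have $\Gamma^u\subset[\Gamma,\Gamma]$ by (F1). By (3), $|\Gamma^u|$ is therefore at most $9$, $3$ and $1$ in the three stated ranges. Since $k'/k$ is unramified, $D^u$ is the image of $\Gamma^u$. ∎

**Proposition 9.** *Let $L/K$ be a finite Galois extension unramified outside $\mathfrak t$. Suppose that a decomposition group $D$ at $\mathfrak t$ has exponent dividing $3$ and class at most $2$. Then $H=\operatorname{Gal}(L/K)$ is a $3$-group.*

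*Proof.* Suppose not, and let $I\subset D$ be the inertia group. Since $K$ has no nontrivial unramified extension, the conjugates of $I$ generate $H$. So $I\ne1$, and $I$ does not have index $2$. The index is not $1$ or $3$ either, because $H$ is not a $3$-group. Hence
$$n:=[L:\mathbb Q]\ge8|I| .$$

The root discriminant of $L$ is $\operatorname{rd}(L)=3^{(1+d)/2}$, where
$$d=\int_{-1}^\infty\Bigl(1-\frac1{|D^u|}\Bigr)du$$
is the valuation of the local different over $k$, normalized by $v(\sqrt{-3})=1$. Here $D^u=I$ for $-1<u\le0$.

The range $u\le3$ contributes at most $4(1-1/|I|)$. By Lemma 8, the range $u>3$ contributes:

- nothing if $|I|\le9$, since $I$ is then abelian;
- at most $\frac23\cdot\frac23=\frac49$ if $|I|=27$, since then $|[I,I]|\le3$;
- at most $\frac13\cdot\frac89+\frac13\cdot\frac23=\frac{14}{27}$ in every case.

On the other hand, the unconditional Odlyzko–Poitou bound [Po] for a totally imaginary field of degree $n$ is
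$$\log\operatorname{rd}(L)\ \ge\ \gamma_{\mathrm{Euler}}+\log4\pi-6.860404\,n^{-2/3}\ >\ 3.108-6.861\,n^{-2/3}.$$
The two bounds compare as follows.

| order of $I$ | $d\le$ | $\log\operatorname{rd}(L)<$ | $n\ge$ | $\log\operatorname{rd}(L)>$ |
|---|---|---|---|---|
| $3$ | $8/3$ | $2.015$ | $24$ | $2.283$ |
| $9$ | $32/9$ | $2.503$ | $72$ | $2.711$ |
| $27$ | $116/27$ | $2.910$ | $216$ | $2.917$ |
| $81$ | $362/81$ | $3.005$ | $648$ | $3.016$ |
| $\ge243$ | $122/27$ | $3.032$ | $1944$ | $3.063$ |

Every row is a contradiction. ∎

## 7. Proof of Theorem 1

Suppose the theorem is false, and let $s$ be as in Proposition 7. It preserves a lattice over the ring of integers of a finite extension of $\mathbb Q_3$. Choose a basis of this lattice adapted to the flag at $\mathfrak t$.

Since $\omega\in K$, we have $\varepsilon\equiv1\pmod3$ on $G_K$. So, modulo the maximal ideal and up to scalars, $G_{K_{\mathfrak t}}$ acts by unipotent upper triangular $3\times3$ matrices. In characteristic $3$ these matrices form a group of exponent $3$ and class $2$. By Proposition 9, the projective image of the reduction of $s$ is a $3$-group. Hence the projective image $\Pi$ of $s$ is a pro-$3$ group.

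Suppose the image of inertia at $\mathfrak t$ were a proper subgroup of $\Pi$. It would then lie in an open normal subgroup of index $3$, and $K$ would have an unramified cubic extension. So inertia surjects onto $\Pi$.

It follows that all of $G_K$ preserves the flag. Let $\psi_0,\psi_1,\psi_2$ be the resulting diagonal characters of $G_K$. The character $\psi_1\psi_0^{-1}\varepsilon$ is trivial on $G_{K_\mathfrak t}$ and unramified elsewhere, so it is trivial.

Therefore, at any finite place $v\neq\mathfrak t$, two eigenvalues of $s(\mathrm{Frob}_v)$ have ratio equal to the norm of $v$. But $s$ is unramified and pure at $v$, so all these eigenvalues have the same weight. This contradiction proves Theorem 1. ∎
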